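\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\calO}{\mathcal O}\newcommand{\calN}{\mathcal N}
\newcommand{\Dec}{\mathrm{Dec}}\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nm}{\mathrm N}\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}
\newcommand{\gc}{\mathfrak c}\newcommand{\gP}{\mathfrak P}
\newcommand{\gM}{\mathfrak M}

\title{Number of integers represented by decomposable forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

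\begin{document}
\maketitle

\begin{abstract}
Let $F$ be an integral form in $n$ variables which is a product of $d>n$ linear forms in general position. We prove that $F$ represents $\asymp N^{n/d}$ integers up to $N$. A positive proportion of them are represented essentially once, and are missed by any prescribed finite set of such forms not isomorphic to $F$. We obtain an asymptotic formula when $F$ has a rational factor of degree $n$, and an asymptotic formula with a power saving when $F$ is a norm form from a Galois field and $n>5d/6$. The degree is not required to be large compared with $n$.
\end{abstract}

\section{Introduction}

Fix integers $d>n\ge2$. Let $\Dec(n,d)$ be the set of forms in $\Z[X_1,\dots,X_n]$ which split over $\overline\Q$ into $d$ linear factors, any $n$ of which are linearly independent. For $n=2$ these are the binary forms of degree $d$ with nonzero discriminant. We call $F$ and $G$ \emph{isomorphic} when $G\circ\gamma=F$ for some $\gamma\in\GL(n,\Q)$. The group $\Aut F$ of those $\gamma$ with $F\circ\gamma=F$ is finite, since it permutes $d\ge n+1$ hyperplanes in general position. A value of $F$ is \emph{represented essentially once} if its integral representations all lie in one orbit of $\Aut F$. Put
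\[
\calN(F,G;N):=\sharp\{h\in F(\Z^n)\cap G(\Z^n):0<|h|\le N\}.
\]
Our first theorem applies to every form of $\Dec(n,d)$.

\begin{theorem}\label{T1}
Let $F,G_1,\dots,G_s\in\Dec(n,d)$, with no $G_j$ isomorphic to $F$. Then, as $N\to\infty$,
\[
\calN(F,F;N)\asymp N^{n/d}.
\]
Moreover, there are $\gg N^{n/d}$ integers $h$ with $0<|h|\le N$ which are represented essentially once by $F$ and are not represented by any $G_j$.
\end{theorem}

Some remarks will place this statement among earlier results.

\begin{remark}
For irreducible binary forms the order of magnitude is due to Erd\H os and Mahler \cite{EM}. Hooley obtained asymptotic formulas in several cases, including cubic forms \cite{Ho1} and products of rational linear forms \cite{Ho2}. Heath-Brown \cite{HB} showed that almost all values of a binary form are represented essentially once, and Stewart and Xiao \cite{SX} proved the asymptotic formula for all of $\Dec(2,d)$. Fouvry and Waldschmidt \cite{FW} bounded $\calN(F,G;N)$ for non-isomorphic binary forms and applied the bound to families.
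\end{remark}

\begin{remark}
For $n\ge3$, Thunder \cite{Th} counted the \emph{solutions} of $|F(x)|\le N$ for forms of finite type; see also \cite{St}. We know of no earlier result giving the exact order of the number of \emph{values}. The equation $F(x)=G(y)\ne0$ has $O(B^{n+\eps})$ solutions of size at most $B$, by the divisor bound, and one has to go below $B^n$. The determinant method does this for $n=2$. In more variables it calls for a very large degree, as in the work of Salberger and Wooley \cite{SW} on diagonal forms.
\end{remark}

\begin{remark}
We proceed differently. Fixing a divisor of $F(x)$ slightly smaller than $B^n$ confines $x$ and $y$ to two lattices. In reduced bases the equation has tiny unknowns and huge coefficients, and we show that this forces $y$ to depend linearly on $x$. The use of such lattices comes from Greaves \cite{Gr}; see \cite{Xi} for decomposable forms. Heath-Brown \cite[Theorem 4]{HB} observed that small points on a hypersurface of large height satisfy a second equation. Here we produce $n$ independent equations.
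\end{remark}

\subsection{The expected main term}
Let $V_F$ be the volume of $\{x\in\R^n:|F(x)|\le1\}$, which is finite (see \S\ref{S2}). The function
\[
\nu(x):=\sharp\{\gamma\in\Aut F:\gamma x\in\Z^n\}
\]
is periodic on $\Z^n$. Let $W_F$ be the mean value of $1/\nu$, a positive rational number. For $n=2$, the product $W_FV_F$ is the constant of \cite{SX}.

\subsection{Two asymptotic formulas}

\begin{theorem}\label{T2}
Suppose that $F\in\Dec(n,d)$ is divisible by a form of degree $n$ with rational coefficients. Then
\[
\calN(F,F;N)=(W_FV_F+o(1))N^{n/d},
\]
and $\calN(F,G;N)=o(N^{n/d})$ for every $G\in\Dec(n,d)$ not isomorphic to $F$.
\end{theorem}

By a \emph{norm form from} a number field $K$ we mean a form $\Nm_{K/\Q}(\omega_1X_1+\dots+\omega_nX_n)$, where the $\omega_i$ are integers of $K$.

\begin{theorem}\label{T3}
Suppose that $5d/6<n<d$. There is $\vartheta<n/d$, depending only on $n$ and $d$, with the following property. If $F,G\in\Dec(n,d)$ are norm forms from a Galois field $K$ of degree $d$, then
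\[
\calN(F,F;N)=W_FV_FN^{n/d}+O(N^{\vartheta}),
\]
and $\calN(F,G;N)=O(N^\vartheta)$ unless $F$ and $G$ are isomorphic.
\end{theorem}

\begin{remark}
We expect the conclusion of Theorem \ref{T2} to hold for all $F\in\Dec(n,d)$, but we do not prove this. For a norm form from a general field, our arguments do not reach the values which are a small multiple of a prime.
\end{remark}

\subsection{Some applications}

\subsubsection{Resultants}
Let $f\in\Z[t]$ be monic and squarefree of degree $d>n$. By Vandermonde's formula,
\[
F=\prod_{f(\theta)=0}(X_1+\theta X_2+\dots+\theta^{n-1}X_n)
\]
lies in $\Dec(n,d)$. So Theorem \ref{T1} covers all the classical incomplete norm forms. Theorem \ref{T2} applies when $f$ has a factor of degree $n$, for instance to the quartic form $X(X^3+2Y^3+4Z^3-6XYZ)$. Theorem \ref{T3} applies when $f$ is a cyclotomic polynomial and $n>5d/6$.

\subsubsection{Families}
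Adapting \cite{FW}, let $\mathcal F=\bigcup_{e>n}\mathcal F_e$ be a set of pairwise non-isomorphic forms, with $\mathcal F_e\subset\Dec(n,e)$ and $\sharp\mathcal F_e\le e^{O(1)}$. We call $\mathcal F$ \emph{$A$--regular} if there are $d_0\ge0$ and $0<\kappa<A$ such that $|x|\le\kappa|F(x)|^{1/(e-d_0)}$ whenever $e$ is large, $F\in\mathcal F_e$, $x\in\Z^n$, $|x|\ge A$ and $F(x)\ne0$. Here $|x|$ is the sup norm.

\begin{corollary}
Let $\mathcal F$ be $A$--regular, with $\mathcal F_d\ne\emptyset$. The number of integers in $[-N,N]$ of the shape $F(x)$, with $F\in\mathcal F$, $\deg F\ge d$ and $|x|\ge A$, is $\asymp N^{n/d}$. If each form of $\mathcal F_d$ has a rational factor of degree $n$, this number is asymptotic to $\sum_{F\in\mathcal F_d}W_FV_F\,N^{n/d}$.
\end{corollary}

\begin{proof}
For forms of degree $e$ beyond some constant, regularity gives $e\ll\log N$ and $|x|\ll N^{1/(d+1)}$. These forms contribute $O(N^{n/(d+1)+\eps})$ values. So do the finitely many other forms of degree greater than $d$, by Theorem \ref{T1}. Now apply Theorems \ref{T1} and \ref{T2} to $\mathcal F_d$.
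\end{proof}

\subsection{Notation}
Implied constants may depend on the forms, on an arbitrary $\eps>0$ and on parameters declared fixed. Let $\Omega\subset\C$ be a Galois number field over which the forms split, and $\calO$ its ring of integers. We write
\[
c_FF=L_1\cdots L_d,\qquad c_GG=M_1\cdots M_d,
\]
where $c_F,c_G$ are nonzero integers, and the linear forms have coefficients in $\calO$ and are permuted by $\mathrm{Gal}(\Omega/\Q)$. For $x\in\Z^n$, the product of the $L_i(x)$ over a Galois stable set of indices is thus a rational integer. For an algebraic number or vector $z$, we let $|z|$ be the largest modulus of a conjugate of a coordinate.

A \emph{reduced basis} of a lattice is a basis $(b_i)$ such that $|\sum v_ib_i|\gg\max|v_i||b_i|$ and $\prod|b_i|$ has the order of the covolume. Every lattice has one.

An integral solution of $F(x)=G(y)\ne0$ is \emph{trivial} if $y=\gamma x$ for some $\gamma\in\GL(n,\Q)$ with $G\circ\gamma=F$. We call $x$ \emph{$B$--exceptional} if it occurs in a nontrivial solution with $|y|\le B$. Finally, $E_{F,G}(B)$ is the number of $B$--exceptional $x$ with $|x|\le B$.

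\section{Reduction to points in a box}\label{S2}

Put $\eta=4^{-d}/2$. For $N\ge2$ and $1\le A\le N$, put
\[
B=AN^{1/d},\qquad \Delta=A^{-1/2}N^{n/d}+N^{n/d-\eta}.
\]

\begin{proposition}\label{box}
Let $F,G\in\Dec(n,d)$. Only $O(\Delta)$ integers $h$ with $0<|h|\le N$ have a representation $h=F(x)$ with $|x|>B$. Furthermore,
\[
\calN(F,F;N)=W_FV_FN^{n/d}+O\bigl(\Delta+B^{n-1}+E_{F,F}(B)\bigr),
\]
and $\calN(F,G;N)\ll\Delta+E_{F,G}(B)$ when $F$ and $G$ are not isomorphic.
\end{proposition}

The proof follows ideas of \cite{Th}. Some extra care is needed because $F$ may have rational zeros, and may take a nonzero value infinitely often.

\subsection{Two lemmas}
We use a consequence of the Subspace Theorem due to Evertse \cite[Theorem 1]{Ev}. If $z_1,\dots,z_k\in\calO$ have sum zero and no proper nonempty subsum vanishes, then the height of $(z_1:\dots:z_k)$ is $\ll_{\Omega,k}\prod|\Nm_{\Omega/\Q}z_i|^2$.

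\begin{lemma}\label{size}
\textup{(i)} Outside finitely many proper subspaces of $\Q^n$, every $x\in\Z^n$ with $0<|F(x)|\le N$ satisfies $|x|\le N^{O(1)}$.

\textup{(ii)} Let $U$ be a fixed subspace of $\Q^n$. Every value $h$ of $F$ on $U\cap\Z^n$ with $0<|h|\le N$ is taken at some $x\in U\cap\Z^n$ with $|x|\le N^{O(1)}$.
\end{lemma}

\begin{proof}
Suppose that $F$ does not vanish identically on $U$, and consider the minimal linear relations among the $L_i|_U$. Partition the indices into classes, as finely as possible, so that each relation involves only one class. A proper subsum of a minimal relation is a nonzero form on $U$. Hence, outside finitely many proper subspaces of $U$, Evertse's theorem gives
\begin{equation}\label{ratio}
|L_i(x)|\le N^{O(1)}|L_j(x)|\quad\text{for $i,j$ in the same class.}
\end{equation}
In this proof and the rest of \S\ref{S2}, $|L_i(x)|$ is the ordinary modulus. For $U=\Q^n$ there is only one class, and (i) follows.

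For (ii), induction on $\dim U$ lets us assume \eqref{ratio}. The dual of $U\otimes\Omega$ is the direct sum of the spans of the classes. So the endomorphisms of $U$ which multiply each $L_i$ by a scalar form a product of number fields, with one complex embedding for each class. Consider the order preserving $U\cap\Z^n$. The squares of its units leave $F$ invariant. By Dirichlet's unit theorem, we can multiply $x$ by such a square so that \eqref{ratio} holds throughout each Galois orbit of classes. The product of the $L_i(x)$ over such an orbit divides $c_FF(x)$. Hence every $|L_i(x)|$ is at most $N^{O(1)}$.
\end{proof}

\begin{lemma}\label{dyadic}
Let $a_1,\dots,a_d>0$. Let $\mathcal X\subset\Z^n$ be a set of points with $a_i<|L_i(x)|\le2a_i$ for all $i$ and $|F(x)|\le N$. If $\mathcal X$ spans $\Q^n$, then $\sharp\mathcal X$ is at most a constant times the product of the $n$ smallest $a_i$. Otherwise $\sharp\mathcal X\ll N^{n/d-2\eta}$.
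\end{lemma}

\begin{proof}
Assume $\mathcal X\neq\emptyset$. Let $U$ be its span and $e_1,\dots,e_k$ a basis of $U\cap\Z^n$. For a set $I$ of $k$ indices put $D_I=\det(L_i(e_j))_{i\in I,\,j\le k}$. A symmetric convex body containing $k$ independent points of $\Z^k$ contains $O(\text{volume})$ such points. Therefore
\begin{equation}\label{vol}
\sharp\mathcal X\ll|D_I|^{-1}\prod_{i\in I}a_i\qquad(D_I\ne0),
\end{equation}
with the ordinary modulus of $D_I$. This settles the case $k=n$.

Let $k<n$. Choose uniformly a set $J$ of $n$ indices, and then uniformly a subset $I\subset J$ with $D_I\ne0$. For each $i$ there is a choice with $i\in J\setminus I$, because the other $d-1\ge n$ forms span the dual of $U$. So the probability $\theta_i$ that $i\in I$ is at most $n/d-2\eta$.

Take the corresponding geometric mean of \eqref{vol}. The law of $I$ is Galois invariant and the $D_I$ are algebraic integers, so the geometric mean of $|D_I|$ is at least $1$. Thus $\sharp\mathcal X\ll\prod a_i^{\theta_i}$. On each Galois orbit, $\theta_i$ is constant and $\prod a_i\gg1$. We may therefore raise every $\theta_i$ to $n/d-2\eta$.
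\end{proof}

\subsection{Proof of Proposition \ref{box}}
Fix $C$. We first show that
\begin{equation}\label{tail}
\sharp\{x\in\Z^n:0<|F(x)|\le N,\ B<|x|\le N^C\}\ll\Delta.
\end{equation}
Apply Lemma \ref{dyadic} with the $a_i$ powers of $2$. By Liouville's inequality there are $O((\log N)^d)$ relevant choices. Those for which $\mathcal X$ does not span $\Q^n$ contribute $O(N^{n/d-\eta})$.

For the others put $X=\max a_i\gg B$ and $\Pi=\prod a_i\ll N$. At least $d-n+1$ of the $a_i$ are $\gg X$, so $\sharp\mathcal X\ll\Pi X^{n-d}$. Each $a_i$ lies in $[\Pi X^{1-d},X]$, so given values of $X$ and $\Pi$ come from $O((X^d/\Pi)^{1/(2d)})$ choices. Summing over $X$ and $\Pi$ gives $O(A^{-1/2}N^{n/d})$, and \eqref{tail} follows. The same sum bounds the volume of $\{|F(x)|\le N,\ |x|>B\}$. In particular $V_F$ is finite.

By Lemmas \ref{size}(ii) and \ref{dyadic}, the subspaces of Lemma \ref{size}(i) supply $O(N^{n/d-\eta})$ values. Together with \eqref{tail}, this proves the first assertion, and the bound for $\calN(F,G;N)$ follows.

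Up to $O(\Delta)$, we now have $\calN(F,F;N)=\sum1/r(x)$. The sum is over $|x|\le B$ with $0<|F(x)|\le N$, and $r(x)$ counts the $y$ with $|y|\le B$ and $F(y)=F(x)$. We have $r(x)=\nu(x)$ unless $x$ is $B$--exceptional, or is fixed by a nontrivial automorphism, or satisfies $|x|\gg B$. There are $O(E_{F,F}(B)+B^{n-1}+\Delta)$ such points. Finally, Davenport's Lipschitz principle \cite{D1} counts the points of each residue class in the region $\{|x|\le B,\ |F(x)|\le N\}$ by volume, with an error $O(B^{n-1})$. This gives the main term. \qed

\section{Small solutions of equations with large coefficients}

From now on $c=1/(n+3)$, and $T$ is large.

\subsection{Two preliminary results}
We recall \cite[Theorem 15]{HB}. Let $P\in\Z[t,w]$ be absolutely irreducible of degree at most $D$, and let $\Theta$ be the largest of the numbers $T_1^iT_2^j$ over the monomials $t^iw^j$ of $P$. Then the number of integral zeros of $P$ with $|t|\le T_1$ and $|w|\le T_2$ is
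\begin{equation}\label{HB}
\ll_{D,\eps}\Theta^\eps\exp\bigl(\log T_1\log T_2/\log\Theta\bigr).
\end{equation}

\begin{lemma}\label{roots}
Let $\Phi\in\Q[u_1,\dots,u_n,w]$ be a nonzero form of degree at most $D$. There is a set of at most $D$ rational linear forms with the following property. Apart from $O_{n,D}(T^{n-c})$ values of $u$, every integral zero of $\Phi$ with $|u|\le T$ and $|w|\le T^{n+1}$ satisfies $w=l(u)$ for some $l$ in the set.
\end{lemma}

\begin{proof}
Treat the absolutely irreducible factors separately. A factor which is free of $w$, or is not proportional to a rational form, confines $u$ to a hypersurface of bounded degree. This leaves $O(T^{n-1})$ values of $u$. The other linear factors give the forms $l$.

So let $\Phi$ be rational, absolutely irreducible and nonlinear, with $\Phi_w\neq0$. The algebraic function $w=\varphi(u)$ defined by $\Phi$ is not a polynomial. After renumbering, we thus have $\partial^{D+1}\varphi/\partial u_1^{D+1}\ne0$. This derivative equals $\Psi/\Phi_w^{2D+1}$ for a polynomial $\Psi(u,w)$ of bounded degree, and $\Phi\nmid\Psi\Phi_w$. Eliminating $w$, we see that the common zeros of $\Phi$ and $\Psi\Phi_w$ involve $O(T^{n-1})$ values of $u$. Discard them.

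Now fix $u_2,\dots,u_n$. Each remaining zero lies on an absolutely irreducible factor $P(u_1,w)$ which involves $w$ and does not define the graph of a polynomial in $u_1$. Hence $P$ has a monomial divisible by $w^2$ or by $u_1w$. If $P$ is not proportional to a rational polynomial, it has $O(1)$ rational zeros. Otherwise \eqref{HB} applies with $\Theta\ge T^{n+2}$ and gives $O(T^{1-c})$ zeros.
\end{proof}

\begin{lemma}\label{field}
Let $f\in\Q[u_1,\dots,u_n]$ be a nonzero form of degree $d$, with a linear factor $l$ defined over $\Omega$. Suppose that $\sum\xi_i\,\partial f/\partial u_i=0$, where the $\xi_i\in\Z[u]$ are not all zero, have degree at most $D$ and have coefficients bounded by $H$. Then $l(z)=0$ for some nonzero $z\in\calO^n$ with $|z|\ll_{n,D}H$.
\end{lemma}

\begin{proof}
Write $l=\sum\lambda_iu_i$. The hypothesis implies that $l$ divides $\sum\lambda_i\xi_i$, say $\sum\lambda_i\xi_i=Ql$. By Gauss's lemma at each finite place, $Q$ has coefficients in $\calO$. At each infinite place the size of polynomials of bounded degree is multiplicative up to constants. So all conjugates of these coefficients are $O(H)$.

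We have $\sum\lambda_i(\xi_i-Qu_i)=0$. The polynomials $\xi_i-Qu_i$ do not all vanish, for otherwise Euler's identity would give $Qf=0$, and then every $\xi_i$ would be zero. Take for $z$ the vector of their coefficients at a suitable monomial.
\end{proof}

\subsection{Linearity of the solutions}

\begin{proposition}\label{rigid}
There is a constant $C_0=C_0(n,d)$ with the following property. Let $f\ne0$ and $g$ be rational forms of degree $d$ in $n$ variables. Suppose that $f$ has a linear factor over $\Omega$ with no zero $z\in\calO^n$ such that $0<|z|\le T^{C_0}$. Then, apart from $O_{n,d}(T^{n-c})$ values of $u$, every integral solution of
\begin{equation}\label{fg}
f(u)=g(v),\qquad|u|\le T,\quad|v|\le T^{n+1},
\end{equation}
satisfies $v=\gamma u$ for a rational matrix $\gamma$ with $g\circ\gamma=f$.
\end{proposition}

\begin{proof}
Consider the space of pairs $(f^*,g^*)$ of rational forms of degree $d$ such that $f^*(u)=g^*(v)$ at every solution of \eqref{fg}. It contains $(f,g)$. By Cramer's rule it has a basis $(f_k,g_k)$ with integer coefficients of size $T^{O(1)}$.

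We claim that the matrix $(\partial f_k/\partial u_i)$ has rank $n$ over $\Q(u)$. If not, its minors give a nonzero vector $(\xi_i)$ of polynomials, of bounded degree and with integer coefficients of size $T^{O(1)}$, such that $\sum\xi_i\,\partial f_k/\partial u_i=0$ for all $k$. The same relation then holds for $f$. For $C_0$ large enough this contradicts Lemma \ref{field}.

We may thus assume that $f_1,\dots,f_n$ are algebraically independent. For each $j$, the $n+1$ forms $g_1,\dots,g_n,v_j^d$ in $n$ variables satisfy a nonzero homogeneous relation $P_j$ of bounded degree, by a count of dimensions. The form
\[
\Phi_j(u,w)=P_j(f_1(u),\dots,f_n(u),w^d)
\]
is nonzero, and $\Phi_j(u,v_j)=0$ at every solution of \eqref{fg}. By Lemma \ref{roots}, outside $O(T^{n-c})$ values of $u$ we have $v=\gamma u$, with $\gamma$ in a set of $O(1)$ matrices. A matrix with $g\circ\gamma\ne f$ accounts for only $O(T^{n-1})$ values of $u$.
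\end{proof}

\subsection{Fixing a divisor of the value}
A \emph{cell} is a pair $(q,\Gamma)$, where $q$ is a positive integer and $\Gamma\in\GL(n,\Q)$. Its \emph{points} are the $x=\Gamma u\in\Z^n$ with $u\in\Z^n$, $|u|\le T$ and $q\mid F(x)$. The cell is \emph{generic} if, for some $i$, we have $L_i(\Gamma z)\ne0$ for all $z\in\calO^n$ with $0<|z|\le T^{C_0}$.

\begin{proposition}\label{cells}
Let $F,G\in\Dec(n,d)$ and $B\ge T^{n+1}$. Let $\mathcal C$ be a set of generic cells in which each $q$ occurs $O(B^\eps)$ times. Then the number of pairs formed by a cell of $\mathcal C$ and a $B$--exceptional point of that cell is
\[
\ll B^\eps\bigl(T^{n-c}\,\sharp\mathcal C+B^n/T\bigr).
\]
\end{proposition}

\begin{proof}
We may suppose $q\ll B^d$. To each of the $O(B^\eps)$ factorizations $q\calO=\ga_1\cdots\ga_d$ attach the lattice
\[
\Lambda=\{y\in\Z^n:M_j(y)\in\ga_j\text{ for all }j\}.
\]
Every $y$ with $q\mid G(y)\ne0$ lies in one of these lattices. Call $\Lambda$ \emph{relevant} if it contains some $y$ with $|y|\le B$ and $G(y)\ne0$. Put $Y=CB/T^{n+1}$, with $C$ a large constant. Call $q$ \emph{bad} if one of its relevant lattices contains a vector $z$ with $0<|z|\le Y$.

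For such $y$ and $z$, the set $J=\{j:M_j(z)=0\}$ is Galois stable and has $k\le n-1$ elements. The integer $q$ divides the nonzero integer
\[
\prod_{j\in J}M_j(y)\cdot\prod_{j\notin J}M_j(z).
\]
The first product is an integer of size $O(B^k)$. The vector $z$ lies in a fixed subspace of dimension $n-k$, so it takes $O(Y^{n-k})$ values. By the divisor bound there are $O(B^{n+\eps}/T^{n+1})$ bad $q$. A cell has $O(T^n)$ points, so the bad $q$ contribute $O(B^{n+\eps}/T)$.

Suppose that $q$ is not bad, and let $\Gamma'$ be the matrix of a reduced basis of a relevant lattice. Its points $y=\Gamma'v$ with $|y|\le B$ satisfy $|v|\le T^{n+1}$. Apply Proposition \ref{rigid} to $f=F\circ\Gamma$ and $g=G\circ\Gamma'$. A matrix $\gamma$ with $g\circ\gamma=f$ is invertible, because the factors of $f$ span the dual space. So it yields only trivial solutions. The cell therefore has $O(B^\eps T^{n-c})$ exceptional points.
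\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Beginning of the proof}
The upper bound is the first assertion of Proposition \ref{box} with $A=1$. For the rest we need generic cells covering a positive proportion of the box $|x|\le B$. Put
\[
\rho=\frac{d-1}{n-1}.
\]
The inequality $d>n$ is equivalent to $n\rho/d>1$. Fix an integer $k$ such that
\[
\theta:=\frac{n\rho}d\Bigl(1-\frac{n^2}k\Bigr)>1.
\]
Fix a small $\delta>0$, put $T=B^\delta$, and define $P$ by $P^{dk}=B^nT^{-n+c/2}$. Let $\mathcal P$ be the set of primes in $[P,PT^{c/(4dk)}]$ which split completely in $\Omega$. By Chebotarev's theorem, $\sum_{p\in\mathcal P}1/p$ has a positive limit as $B\to\infty$. Choose a prime ideal $\gP(p)$ of $\calO$ above each $p\in\mathcal P$.

A \emph{chain} is an array $(p_{r,i})$ of distinct primes of $\mathcal P$, with $1\le r\le k$ and $1\le i\le d$. Its product $q$ satisfies
\begin{equation}\label{q}
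B^nT^{-n+c/2}\le q\le B^nT^{-n+3c/4}.
\end{equation}
Give the chain the weight $1/q$. The total weight is $\asymp1$. For $0\le r\le k$ put
\[
\Lambda_r=\{x\in\Z^n:L_i(x)\in\gP(p_{s,i})\text{ for }s\le r,\ i\le d\}.
\]
For large $B$, the lattice $\Lambda_k$ has index $q$, and $q$ divides $F(x)$ on it.

\subsection{Short vectors}

\begin{lemma}\label{short}
Fix $C$. The chains for which $\Lambda_k$ contains a vector $z$ with $0<|z|\le CB/T$ have total weight $o(1)$.
\end{lemma}

\begin{proof}
Suppose that exactly $j\le n-1$ of the $L_i$ vanish at $z$. There are $O((B/T)^{n-j})$ such $z$. A prime $p_{r,i}$ with $L_i(z)\ne0$ divides the norm of $L_i(z)$, so it takes $O(1)$ values. The other $jk$ primes can be chosen in at most $B^{nj/d}$ ways. By \eqref{q} the weight is $\ll T^{-c/2}(TB^{n/d-1})^j$, which is $o(1)$ for small $\delta$.
\end{proof}

The next lemma provides genericity. The device of adding a concave function of the dimension to a logarithmic covolume is borrowed from Eskin, Margulis and Mozes \cite{EMM}.

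\begin{lemma}\label{drift}
Outside a set of chains of weight $o(1)$, every nonzero $w\in\calO\Lambda_k$ with $L_1(w)=0$ satisfies $|w|\gg(B/T)^\theta$.
\end{lemma}

\begin{proof}
Let $S$ be an $\Omega$--subspace of $\ker L_1\subset\Omega^n$, of dimension $j\le n-1$. View $S\cap\calO\Lambda_r$ as a Euclidean $\Z$--lattice through the Minkowski embedding, and put
\[
H_r(S)=\frac{\log\operatorname{covol}(S\cap\calO\Lambda_r)}{[\Omega:\Q]\log P},\qquad
\phi_r(S)=H_r(S)-\rho rj+n\rho j(n-j).
\]
Thus $\phi_r(\{0\})=0$, and $\phi_0\ge0$ for large $P$. The standard inequality for covolumes \cite[Lemma 5.6]{EMM} gives
\begin{equation}\label{sub}
H_r(S\cap S')+H_r(S+S')\le H_r(S)+H_r(S').
\end{equation}

Suppose that the first $r<k$ rows of a chain are given and that $\phi_r\ge0$ on all subspaces. We claim that $\phi_{r+1}\ge0$ on all subspaces, provided that the next row avoids a set of $O(1)$ primes.

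Since $H_{r+1}\ge H_r$, only subspaces with $\phi_r(S)<n\rho$ need attention. There is at most one of these in each dimension. Indeed, for two of them \eqref{sub} would give
\[
\phi_r(S\cap S')+\phi_r(S+S')\le\phi_r(S)+\phi_r(S')-2n\rho<0.
\]
Let $S\ne\{0\}$ be such a subspace. Then $H_0(S)\le H_r(S)=O(1)$, so $S\cap\calO^n$ has a $\Z$--basis of size $P^{O(1)}$. For each $L_i$ not vanishing on $S$, choose a basis vector $w_i$ with $L_i(w_i)\ne0$. Exclude the $O(1)$ primes of $\mathcal P$ which divide the norm of some $L_i(w_i)$.

After extension of scalars to $\calO$, the condition $L_i(x)\in\gP(p)$ becomes
\[
(\sigma L_i)(w)\in\sigma\gP(p)\quad\text{for all }\sigma\in\mathrm{Gal}(\Omega/\Q).
\]
If $p$ is not excluded, this defines a sublattice of $S\cap\calO^n$ of index $p^{e_i}$, where $e_i$ is the number of $\sigma$ with $\sigma L_i|_S\ne0$. At most $n-j$ of the $L_i$ vanish on $S$, so $\sum_ie_i\ge[\Omega:\Q](d-n+j)$. Indices at distinct primes multiply. Hence
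\[
H_{r+1}(S)-H_r(S)\ge d-n+j\ge\rho j,
\]
which proves the claim.

It follows that $\phi_k\ge0$ outside a set of chains of weight $O(1/P)$. For $S=\Omega w$ this gives $|w|\gg P^{H_k(S)}\ge P^{\rho(k-n^2)}\ge(B/T)^\theta$.
\end{proof}

\subsection{End of the proof}
Discard the chains excluded by Lemma \ref{short}, with $C$ large, and by Lemma \ref{drift}. For each remaining chain let $\Gamma$ be the matrix of a reduced basis of $\Lambda_k$. Every $x\in\Lambda_k$ with $|x|\le B$ is a point of the cell $(q,\Gamma)$. The entries of $\Gamma$ are $\ll q(B/T)^{1-n}\le B$, so $|\Gamma z|\ll BT^{C_0}$ when $|z|\le T^{C_0}$. For $\delta$ small enough, Lemma \ref{drift} shows that the cell is generic.

By the pigeonhole principle, $\Lambda_k$ has at least $B^n/q\ge T^{n-3c/4}$ points with $|x|\le B$. Only $O(T^{n-1})$ of them are zeros of $F$. So there are $\gg B^n$ pairs formed by a remaining chain and a point $x\in\Lambda_k$ with $|x|\le B$ and $F(x)\ne0$.

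Each $q$ comes from $O(1)$ chains, so there are $O(B^nT^{-n+3c/4})$ cells. Apply Proposition \ref{cells} with $B\log B$ in place of $B$, taking for $G$ each of $F,G_1,\dots,G_s$. It shows that $x$ is $(B\log B)$--exceptional in only $O(B^{n+\eps}T^{-c/4})=o(B^n)$ of the pairs. Each $x$ occurs in $O(1)$ pairs, because $F(x)$ has $O(1)$ prime factors in $\mathcal P$. We thus have $\gg B^n$ points which are not exceptional for any of these forms. At most $\sharp\Aut F$ of them give the same value of $F$.

Take for $B$ a small constant multiple of $N^{1/d}$, so that these $\gg N^{n/d}$ values lie in $[-N,N]$. By Proposition \ref{box}, only $o(N^{n/d})$ of them are taken by $F$ or by some $G_j$ at a point with $|y|>B\log B$. The others have the required properties. \qed

\section{Proof of Theorem \ref{T2}}

We prove that $E_{F,G}(B)=o(B^n)$ for every $G\in\Dec(n,d)$. The theorem then follows from Proposition \ref{box}, on letting first $N$ and then $A$ tend to infinity.

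Let $L_1,\dots,L_n$ be the linear factors of the rational divisor of degree $n$. They identify $\Q^n$ with a product of number fields $\mathcal A=\prod K_s$, with one field for each Galois orbit, and they become the homomorphisms $\mathcal A\to\C$. The lattice $\Z^n$ has finite index in the maximal order $\calO_{\mathcal A}$. Write $n_s=[K_s:\Q]$, and let $\Nm$ be the norm of $\mathcal A$.

\subsection{Almost every point has a small divisor}
Put $c'=c/(2n)$. Let $\mathcal U(T)$ be the set of $u=(u_s)\in\calO_{\mathcal A}$ such that each $u_s$ generates a prime ideal with norm in $[T^{n_s(1-c')},T^{n_s}]$. We use one generator for each ideal, chosen so that its conjugates have comparable moduli. By the prime ideal theorem for the principal class, $\sum_{u\in\mathcal U(T)}|\Nm u|^{-1}$ tends to a constant $\varpi>0$.

Fix a small $\delta>0$ and an integer $k$. Put $T_j=B^{\delta/2^j}$ for $1\le j\le k$, and let $Z_j(x)$ count the $u\in\mathcal U(T_j)$ dividing $x$. Consider an ideal generated by one such $u$, or the least common multiple of two such ideals. It contains a proportion $(1+o(1))/(\text{its norm})$ of the points with $|x|\le B$.

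So, on this box, $Z_j$ has mean $\varpi+o(1)$ and bounded second moment. Distinct $Z_j$ involve disjoint sets of prime ideals and have covariance $o(1)$. As in Tur\'an's method, Chebyshev's inequality shows that all the $Z_j$ vanish on a proportion at most $O(1/k)+o(1)$ of the box. The implied constant does not depend on $k$.

Since $k$ is arbitrary, it remains to show, for each $T=T_j$, that $o(B^n)$ exceptional points of the box have a divisor in $\mathcal U(T)$.

\subsection{End of the proof}
Write such a point as $x=\kappa u$. Then $\kappa\in\calO_{\mathcal A}$, $\Nm\kappa\ne0$ and $|\kappa|\ll B/T^{1-c'}$. Let $\Gamma_\kappa$ be the matrix of $u\mapsto\kappa u$, where $u$ is written in a fixed basis of $\calO_{\mathcal A}$. Put $q_\kappa=|\Nm\kappa|/\gcd(\Nm\kappa,c_F)$, which divides $F(x)$.

Then $x$ is a point of the cell $(q_\kappa,\Gamma_\kappa)$, with a constant multiple of $T$ as parameter. There are $O(B^nT^{-n+c/2})$ such cells. Each $q$ occurs $O(B^\eps)$ times, by the divisor bound and the unit theorem.

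By general position, $L_{n+1}=\sum_{i\le n}\lambda_iL_i$ with every $\lambda_i\ne0$. Hence
\[
L_{n+1}(\Gamma_\kappa z)=\sum_{i\le n}\lambda_iL_i(\Gamma_1z)L_i(\kappa).
\]
For each $z\ne0$ this is a nonzero linear form in $\kappa$, with $O(B^{n-1})$ zeros in our range. So at most $B^{n-1}T^{O(1)}$ cells fail to be generic. For small $\delta$ they contain $o(B^n)$ points. By Proposition \ref{cells}, the generic cells contain $O(B^{n+\eps}T^{-c/2})=o(B^n)$ exceptional points. \qed

\section{Proof of Theorem \ref{T3}}

We prove that $E_{F,G}(B)\ll B^{n-\eta'}$ for some $\eta'=\eta'(n,d)>0$. The theorem then follows from Proposition \ref{box}, with $A$ a small power of $N$. The division into a linear and a bilinear case is modelled on Maynard's work on prime values of norm forms \cite{Ma}. We treat the bilinear case by the circle method.

\subsection{Beginning of the proof}
Take $\Omega=K$, and write $\Nm$ and $\Tr$ for the norm and trace of $K$. Put $m=d-n$, so that $d\ge6m+1$. We regard $x$ and $y$ as elements of $\calO$ lying in the $n$--dimensional $\Q$--subspaces $U_F$ and $U_G$ of $K$ attached to the two forms. We have $|x|,|y|\ll B$ and $\Nm x=\Nm y\ne0$.

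The Galois group acts transitively on the primes above each rational prime. So there are integral ideals $\ga_\tau$, indexed by $\tau\in\mathrm{Gal}(K/\Q)$, such that
\[
(x)=\prod_\tau\ga_\tau,\qquad(y)=\prod_\tau\tau\ga_\tau.
\]

\subsection{The case of one large factor}
Suppose that, for some $\tau$, the ideal $\gc=(x)\ga_\tau^{-1}$ has norm at most $B^{n-1/12}$. The number $\lambda=\tau^{-1}(y)/x$ has norm $1$ and height $B^{O(1)}$. It generates $\gc'\gc^{-1}$, where $\gc'$ is integral and $\Nm\gc'=\Nm\gc$. So $\gc$ determines $\lambda$ up to $O(B^\eps)$ possibilities.

If $\tau(\lambda U_F)=U_G$, the solution is trivial. Otherwise $x$ lies in a proper subspace of $U_F$ determined by $\tau$ and $\lambda$. Let $Y$ be the length of a shortest nonzero vector of $\gc\cap U_F$. There are then $O((B/Y)^{n-1})$ choices for $x$.

By Minkowski's theorem, $Y\ll B^{1-1/(12n)}$. By the divisor bound, $O(Y^nB^\eps)$ ideals $\gc$ have $Y$ in a given dyadic range. This case therefore contributes $O(B^{n-1/(12n)+\eps})$.

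\subsection{The case of small factors}
We may now assume that $\Nm\ga_\tau\ll B^{m+1/12}\le B^{d/6-1/12}$ for all $\tau$. Fix $\delta>0$, small in terms of $d$. Put $\delta'=\delta/(2n)$, and choose a prime $\ell\in[B^\delta,2B^\delta]$. Discard the $O(B^{n-\delta'/d})$ points $x$ for which $\ell\mid\Nm x$ or $|\Nm x|\le B^{d-\delta'}$. All conjugates of a remaining $x$ are $\gg B^{1-\delta'}$.

Choose $\gb_\tau$ in a fixed finite set of integral ideals so that $\ga_\tau\gb_\tau$ is principal. Take a generator $a_\tau$ whose conjugates have comparable moduli. Then $\prod a_\tau=\upsilon\beta x$, where $\beta$ lies in a fixed finite set and $\upsilon$ is a unit with $|\upsilon^{\pm1}|\ll B^{\delta'}$. Dividing one $a_\tau$ by $\upsilon$, we obtain
\[
\prod a_\tau=\beta x,\qquad\prod\tau a_\tau=\beta'y.
\]
Here $\beta'\in\calO$ has bounded norm and height $B^{O(1)}$, so it takes $O(B^\eps)$ values.

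Let $A_\tau$ be the power of $2$ with $A_\tau/2<|a_\tau|\le A_\tau$, and put $B_1=\prod A_\tau$. Then
\[
B^{1-\delta'}\ll B_1\ll B^{1+\delta'},\qquad1\le A_\tau\le B_1^{1/6}.
\]
Fix a nonzero $\mu_0\in\calO$ with $\Tr(\mu_0U_G)=0$, and let $\mu$ be the class of $\mu_0/\beta'$ in $(\calO/\ell)^\times$. Let $\psi$ be the indicator function of $\{z\in(\calO/\ell)^\times:\Tr(\mu z)=0\}$. Write $\sum^*$ for a sum over tuples $(a_\tau)$ of elements of $\calO$ prime to $\ell$ with $|a_\tau|\le A_\tau$.

There are $O(B^\eps)$ choices of $\beta$, $\mu$ and $(A_\tau)$. Since $B_1^n/\ell\ll B^{n-\delta/2}$, it suffices to prove, for each choice, that
\begin{equation}\label{goal}
\sideset{}{^*}\sum_{\prod a_\tau\in\beta U_F}\psi\Bigl(\prod\tau a_\tau\Bigr)\ll B_1^{n+\eps}/\ell.
\end{equation}

Let $A_{\tau_1}\ge A_{\tau_2}$ be the two largest of the $A_\tau$. Then $A_{\tau_2}\ge B_1^{1/(2d)}$. Write $\psi=\psi_0+\psi_1$, where $\psi_0(z)$ is the mean of $\psi(z\,\tau_1(t)/\tau_2(t))$ over $t\in(\calO/\ell)^\times$.

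Over $\overline{\mathbb F}_\ell$ the conjugates $t_\sigma$ of $t$ are independent coordinates, and the trace in question is $\sum_\sigma\sigma(\mu z)\,t_{\sigma\tau_1}/t_{\sigma\tau_2}$. This is a nonzero Laurent polynomial, so $\psi_0\ll1/\ell$. By the divisor bound, $\psi_0$ makes an acceptable contribution to \eqref{goal}.

Let $e_1,\dots,e_m\in\calO$ be a $\Q$--basis of the orthogonal complement of $\beta U_F$ for the trace form. Identify $\xi\in[0,1]^m$ with $\sum\xi_ke_k\in K\otimes\R$. The contribution of $\psi_1$ to \eqref{goal} is $\int S(\xi)\,d\xi$, where
\[
S(\xi)=\sideset{}{^*}\sum\psi_1\Bigl(\prod\tau a_\tau\Bigr)\,e\Bigl(\Tr\bigl(\xi\prod a_\tau\bigr)\Bigr),\qquad e(t)=\exp(2\pi it).
\]

\subsection{Study of the exponential sum}
Fix an integral basis $(\theta_j)$ of $K$, and let $\calO^\vee$ be the dual of $\calO$ for the trace form. Write $|a|_0$ for the largest coordinate of $a$ in absolute value. Write $\|\zeta\|$ for the largest distance from one of the $\Tr(\zeta\theta_j)$ to $\Z$. Put
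\[
\gM(R)=\{\xi\in[0,1]^m:\|\xi a\|<R/B_1\text{ for some }a\in\calO,\ 0<|a|_0<R\}.
\]
For such $\xi$ and $a$ we have $\xi a=w+O(R/B_1)$, with $w\in\calO^\vee$.

\begin{lemma}\label{arcs}
Let $1\le R\le B_1^{1/3}$.

\textup{(i)} The measure of $\gM(R)$ is $O(R^{3m}B_1^{-m+\eps})$.

\textup{(ii)} If $\xi\notin\gM(R)$, then $S(\xi)\ll\ell^{2d}B_1^{d+\eps}R^{-d/2}$.

\textup{(iii)} If $\xi\in\gM(R)$, then $S(\xi)\ll\ell R^{2d}B_1^{d-1/(2d)}$.
\end{lemma}

\begin{proof}
(i) Cover $[0,1]^m$ by $O(R^{2m})$ cubes whose side is a small constant times $R^{-2}$. Let $\xi,\xi'\in\gM(R)$ lie in one cube, with approximations $(a,w)$ and $(a',w')$. Then
\[
a'w-aw'=aa'(\xi-\xi')+O(R^2/B_1)
\]
is an element of $\calO^\vee$ too small to be nonzero. So $\kappa=w/a$ depends only on the cube.

For each embedding $\sigma$ we have $|\sigma\xi-\sigma\kappa|\ll R/(B_1|\sigma a|)$, with ordinary moduli. Fix the dyadic ranges of the $|\sigma a|$, in one of $O(B_1^\eps)$ ways. The $m$ largest of them have product at least $1$.

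Any $m$ of the $\sigma\xi$ are independent linear forms in $\xi_1,\dots,\xi_m$. Indeed, a nonzero complex $\xi$ annihilated by them would give a linear relation among the other $n$ embeddings of $\beta U_F$. The inequalities therefore confine $\xi$ to a set of measure $O((R/B_1)^m)$.

(ii) Since $A_\tau\le B_1^{1/6}$, there is a set $I$ with $B_1^{1/3}\le\prod_{\tau\in I}A_\tau\le B_1^{1/2}$. Put $a=\prod_{\tau\in I}a_\tau$ and $b=\prod_{\tau\notin I}a_\tau$. Fix the classes modulo $\ell$ of $\prod_{\tau\in I}\tau a_\tau$ and of $\prod_{\tau\notin I}\tau a_\tau$. This splits $S(\xi)$ into at most $\ell^{2d}$ sums
\[
S'=\sum_{|a|_0<X/2}\ \sum_{|b|_0<Y}\alpha(a)\alpha'(b)\,e(\Tr(\xi ab)),
\]
with $\alpha,\alpha'\ll B_1^\eps$, $R\le X\le Y$ and $B_1\le XY\ll B_1$.

Apply Cauchy's inequality in $b$ and sum the resulting geometric series. Then sort the values of $\xi(a_1-a_2)$ modulo $\calO^\vee$ into boxes of side $1/Y$. This gives
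\[
|S'|^2\ll B_1^\eps X^dY^{2d}\,\sharp\{a\in\calO:|a|_0<X,\ \|\xi a\|<1/Y\}.
\]
The matrix $(\Tr(\xi\theta_i\theta_j))$ is symmetric. So Davenport's shrinking lemma \cite[Lemma 12.6]{D2} bounds the last cardinality by a constant times
\[
(X/R)^d\,\sharp\{a\in\calO:|a|_0<R,\ \|\xi a\|<R/(XY)\}.
\]
For $\xi\notin\gM(R)$ only $a=0$ is counted here, and (ii) follows.

(iii) Put $\kappa=w/a$ and $r=|\Nm a|\ll R^d$. Then $r\kappa\in\calO^\vee$ and $\xi-\kappa=O(R^d/B_1)$. Fix all the variables except $a_{\tau_1}$ and $a_{\tau_2}$. The function
\[
\psi_1\Bigl(\prod\tau a_\tau\Bigr)\,e\Bigl(\Tr\bigl(\kappa\prod a_\tau\bigr)\Bigr),
\]
taken as zero unless both variables are prime to $\ell$, has period $r\ell$.

Its sum over a period vanishes. To see this, substitute $(ta_{\tau_1},t^{-1}a_{\tau_2})$ and average over $t\in(\calO/r\ell)^\times$. The exponential is unchanged, and $\psi_1$ averages to zero.

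We may assume $r\ell\le A_{\tau_2}$, since the claim is trivial otherwise. Split both ranges into cubes of side $r\ell$. The incomplete cubes form a proportion $O(r\ell/A_{\tau_2})$. On a pair of cubes, $\Tr((\xi-\kappa)\prod a_\tau)$ varies by $O(R^dr\ell/A_{\tau_2})$. This gives (iii).
\end{proof}

\subsection{End of the proof}
Put $R_0=\ell^{4d+2}$. Use parts (i) and (iii) of Lemma \ref{arcs} on $\gM(R_0)$. On the complement use (i) and (ii), with $R$ running dyadically from $R_0$ to $B_1^{1/3}$. Since $3m-d/2\le-1/2$ and $m-d/6\le-1/6$, we obtain
\[
\int|S(\xi)|\,d\xi\ll B_1^{n+\eps}\Bigl(\ell R_0^{3m+2d}B_1^{-1/(2d)}+\ell^{2d}R_0^{-1/2}+\ell^{2d}B_1^{-1/6}\Bigr).
\]
For $\delta$ small enough this is $O(B_1^{n+\eps}/\ell)$. This proves \eqref{goal}, and with it Theorem \ref{T3}. \qed

\end{document}
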